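\documentclass[reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathtools,esint,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\dn}{\,d\mathfrak n}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Critical $p$-Laplace equations for arbitrary norms]{Critical anisotropic $p$-Laplace equations for arbitrary norms in convex domains: classification and a Schoen-type Harnack inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
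Let $H$ be an arbitrary norm on $\R^N$, let $1<p<N$, and let $\Sigma\subset\R^N$ be open and convex. We study nonnegative local weak solutions of
\[
-\operatorname{div}Z=u^{p^*-1},\qquad Z\in\partial(H^p/p)(\nabla u)\quad\text{in }\Sigma,
\]
with zero flux through $\partial\Sigma$. We prove that a nonzero solution exists only if $\Sigma$ is a cone, and that it is then a Sobolev bubble centered at a vertex. Nothing is assumed at infinity, and $H$ need not be even, differentiable or strictly convex. This removes the smoothness and uniform convexity hypothesis from Le's classification in $\R^N$, and it removes the finite-energy hypothesis from the theorem of Ciraolo, Figalli and Roncoroni in convex cones for every $p$. The result also holds with concave weights, and it comes with a Schoen-type Harnack inequality whose constant does not depend on the domain or on the weight.

The proof rests on integral estimates in which the ellipticity constants of the linearized operator never appear. These estimates survive approximation of the norm, the domain and the weight.
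\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}

Let $N\ge2$. In this paper a \emph{norm} is any convex, positively one-homogeneous function $H$ on $\R^N$ which is positive away from the origin. We fix $\Lambda\ge1$ with $\Lambda^{-1}|\xi|\le H(\xi)\le\Lambda|\xi|$ and put
\[
H_0(x)=\sup_{H(\xi)\le1}\xi\cdot x,\qquad \hat H(\xi)=H(-\xi),\qquad \hat H_0(x)=H_0(-x).
\]
Let $\Sigma\subset\R^N$ be a nonempty open convex set, let $n\ge N$ be a real number, and let
\[
\omega=\sigma^{n-N},\qquad \sigma:\Sigma\to(0,\infty)\text{ concave}.
\]
The main case is $n=N$, in which $\omega=1$. We write $d\m=\omega\,dx$ on $\Sigma$ and $\Div Y=\omega^{-1}\operatorname{div}(\omega Y)$. For $1<p<n$ and $\Phi=H^p/p$ we consider
\begin{equation}\label{eq_main}
-\Div Z=u^{p^*-1},\quad Z\in\partial\Phi(\nabla u)\quad\text{in }\Sigma,\qquad Z\cdot\nu=0\quad\text{on }\partial\Sigma,\qquad p^*=\frac{np}{n-p}.
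\end{equation}
Here $\partial\Phi$ is the subdifferential. If $H$ is differentiable away from the origin, then $Z=H^{p-1}\nabla H(\nabla u)$ and the operator is the usual anisotropic $p$-Laplacian.

Let $\Omega\subset\R^N$ be open. A function $u\ge0$ in $W^{1,1}_{\rm loc}(\Sigma\cap\Omega)$ is a \emph{weak solution in $\Sigma\cap\Omega$} if $u,|\nabla u|\in L^p(\Sigma\cap K,\m)$ for all compact $K\subset\Omega$, and if some measurable field $Z$ with $Z\in\partial\Phi(\nabla u)$ a.e.\ satisfies
\[
\int_\Sigma Z\cdot\nabla\varphi\dm=\int_\Sigma u^{p^*-1}\varphi\dm\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\]
Test functions need not vanish on $\partial\Sigma$, and this encodes the boundary condition. A \emph{local weak solution} of \eqref{eq_main} corresponds to $\Omega=\R^N$. Balls are always relative to $\Sigma$:
\[
B_r(x)=\{y\in\Sigma:|y-x|<r\},\qquad B_r=B_r(0).
\]

Set
\[
p'=\frac p{p-1},\quad a=\frac{n-p}p,\quad b=\frac n{p'},\quad \alpha=ap',\quad c_0=(na^{p-1})^{a/p},\quad L(x)=\frac{\hat H_0(x)^{p'}}{p'}.
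\]
Thus $a+b=n-1$. The \emph{bubbles} are
\[
U_{z,\lambda}(x)=c_0\,\lambda^{-a}\Big(1+L\Big(\frac{x-z}\lambda\Big)\Big)^{-a},\qquad z\in\R^N,\ \lambda>0.
\]

For the Euclidean norm and $\Sigma=\R^N$, the classification goes back to Caffarelli, Gidas and Spruck \cite{CGS} when $p=2$. For other $p$ it was obtained in the energy class in \cite{DMMS,Vet,Sci}. The energy condition was removed by Ou \cite{Ou} for $p>(N+1)/3$ and by Zhang \cite{Zha} for all $p$. He, Sun and Wang \cite{HSW} then treated complete manifolds without boundary and with nonnegative Ricci curvature.

The anisotropic theory has been developed under the hypothesis
\begin{equation}\tag{H}\label{H}
H\in C^2(\R^N\setminus\{0\}),\qquad D^2(H^2)\text{ is positive definite on }\R^N\setminus\{0\}.
\end{equation}
Under \eqref{H}, Ciraolo, Figalli and Roncoroni \cite{CFR} classified finite-energy solutions in convex cones (see also \cite{ACG}), and Le \cite{Le} classified all local weak solutions in $\R^N$. In convex cones without finite energy, the best result we know is that of Chen, Dai, Gui and Luo \cite{CDGL}, for the Euclidean norm and $p>(N+1)/3$.

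Hypothesis \eqref{H} excludes every crystalline norm. It also excludes every $\ell^s$ norm with $s\ne2$, and hence the orthotropic operator $\sum_i\partial_i(|\partial_iu|^{p-2}\partial_iu)$ for $p\neq2$. The bubbles are extremals of the Sobolev inequality for all norms \cite{CNV}, but outside \eqref{H} we know of no classification of critical points, even of finite energy. We show that no hypothesis on $H$ is needed, in any convex domain.

\subsection{Why new arguments are needed}

Put $w=(u/c_0)^{-1/a}$, let $X$ be the stress field of $w$, and call $Q=\frac1n\Div X$ the \emph{pressure}. Under \eqref{H}, $Q$ is a subsolution of a linear equation whose coefficients involve $\mathcal A=D^2(\hat H^p/p)(\nabla w)$. For a general norm this matrix is neither bounded nor positive. We therefore approximate by smooth problems and use only estimates that are independent of $\mathcal A$. Three steps of \cite{Zha,Le} have to be replaced.

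\emph{The bound for the pressure.} The maximum principle argument needs $C^1$ compactness. We test the Bochner inequality instead, and integrate the cut-off term by parts along $X$. After this only the derivative $X\cdot\nabla Q$ has to be absorbed, which can be done with dimensional constants. The result is the sharp bound in every $L^k$ mean (Proposition \ref{prop_pressure}).

\emph{The equality case.} There is no uniform strong maximum principle for the linearized operator. Its role is played by a test function depending on $p'L(x)-w$, together with a convexity inequality (Lemma \ref{lem_propagation}).

\emph{The neck region.} The expansion at an isolated singularity in \cite{Le} linearizes the equation, and the Pohozaev identity acquires boundary terms unless it is centered at a vertex. We use the Bochner inequality on sublevel sets of $w$. It shows that most of the flux passes where $Q$ is close to its bubble value. A transport estimate and volume comparison then show that this flux fills the whole ball (Lemma \ref{lem_neck}).

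\emph{Relation to earlier work.} The substitution $w$, the vector field of Section \ref{sec_bochner} and the sign of its boundary term come from \cite{SZ,CFR,Ou}. The scheme consisting of a sharp pressure bound, point selection and first contact is due to Zhang \cite{Zha}, and our weight in Section \ref{sec_pressure} is related to his multiplier. The reflected norm is used as in \cite{CFR,Le}. The closest proof to ours is that of \cite{HSW}, where first contact is excluded by radial comparison and level-set estimates, with constants independent of volume. That proof uses the uniform ellipticity of the Euclidean linearization. Level-set monotonicity formulas of this kind appear in \cite{Col,AFM}, and a Bochner inequality free of derivatives of the source is applied to approximate solutions in \cite{HSWW}. Gaining integrability of the gradient by a further integration by parts is familiar from the orthotropic problem \cite{BBLV}. The weights are those of \cite{CRS}, without the homogeneity assumption. None of the classification theorems above is used in the proofs.

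\subsection{Main results}

In all statements $H$, $\Sigma$, $\omega$, $n$ and $p$ are as above. Constants that depend only on $n$, $p$ and $\Lambda$ are called \emph{structural}.

\begin{theorem}\label{thm_main}
Let $u\not\equiv0$ be a local weak solution of \eqref{eq_main}. Then $u=U_{z,\lambda}$ for some $\lambda>0$ and some $z\in\overline\Sigma$ such that
\begin{equation}\label{eq_cone}
z+t(\Sigma-z)=\Sigma,\qquad \omega(z+t(x-z))=t^{n-N}\omega(x)\qquad(t>0,\ x\in\Sigma).
\end{equation}
Conversely, if \eqref{eq_cone} holds, then $U_{z,\lambda}$ is a solution for every $\lambda>0$.
\end{theorem}

For $\Sigma=\R^N$ and $n=N$ this is \cite[Theorem 1.1]{Le} with \eqref{H} deleted. The Harnack inequality extends in the same way, up to the boundary.

\begin{theorem}\label{thm_schoen}
There is a structural constant $C$ such that, for all $x_0\in\overline\Sigma$ and $R>0$, every weak solution in $B_{3R}(x_0)$ satisfies
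\[
\Big(\sup_{B_R(x_0)}u\Big)\Big(\inf_{B_{2R}(x_0)}u\Big)^{p-1}\le CR^{p-n}.
\]
\end{theorem}

Both theorems follow from a local statement: around a point where a solution is almost maximal, it is close to a bubble on a fixed fraction of the ball.

\begin{theorem}\label{thm_local}
For every $\delta\in(0,1)$ there is $\varepsilon=\varepsilon(\delta,n,p,\Lambda)\in(0,1)$ with the following property. Let $z\in\Sigma$, $\lambda>0$ and $R\ge\lambda/\varepsilon$. If $u$ is a weak solution in $B_R(z)$ with
\[
u\le c_0\lambda^{-a}\quad\text{in }B_R(z),\qquad u(z)\ge(1-\varepsilon)c_0\lambda^{-a},
\]
then $|u/U_{z,\lambda}-1|\le\delta$ in $B_{\varepsilon R}(z)$.
\end{theorem}

Since $n$ is a free parameter, the subcritical Liouville theorem of Serrin and Zou \cite{SZ}, in the range $q>p-1$, extends to all norms and all convex domains.

\begin{corollary}
Let $p>1$ and $q>p-1$, with $q<\frac{Np}{N-p}-1$ if $p<N$. Then the only nonnegative local weak solution of $-\operatorname{div}Z=u^q$, $Z\in\partial\Phi(\nabla u)$ in $\Sigma$, $Z\cdot\nu=0$ on $\partial\Sigma$, is $u\equiv0$.
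\end{corollary}

\begin{proof}
Take $n=p(q+1)/(q+1-p)>\max\{N,p\}$ and $\sigma=1$. Then $p^*-1=q$, and \eqref{eq_cone} fails.
\end{proof}

\begin{remark}
We treat the pure power in flat space. The monotone coefficients of \cite{Zha} and the curved manifolds of \cite{HSW} are not covered by our theorems.
\end{remark}

\subsection{Organization}

Section \ref{sec_prelim} contains the basic estimates and the approximation by smooth problems. The Bochner inequality is derived in Section \ref{sec_bochner}, and the pressure is bounded in Section \ref{sec_pressure}. Theorem \ref{thm_local} is proved in Section \ref{sec_contact}, and Theorems \ref{thm_schoen} and \ref{thm_main} in Section \ref{sec_global}.

\section{Preliminaries}\label{sec_prelim}

\subsection{The norm and the measure}

The Legendre transform of $\hat\Phi=\hat H^p/p$ is $L$. By homogeneity,
\begin{equation}\label{eq_duality}
X\in\partial\hat\Phi(\xi)\quad\Longrightarrow\quad X\cdot\xi=\hat H(\xi)^p=p'L(X).
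\end{equation}
We also have $\Lambda^{-1}|x|\le\hat H_0(x)\le\Lambda|x|$. For a.e.\ $x$, $\hat H(\nabla\hat H_0(x))=1$ and $x\in\partial\hat\Phi(\nabla L(x))$.

For bounded convex open $D\subset\Sigma$, let $W^{1,p}(D,\m)$ consist of the functions in $W^{1,1}_{\rm loc}(D)$ with $u,|\nabla u|\in L^p(D,\m)$. Averages $\fint$ are taken with respect to $\m$.

\begin{lemma}\label{lem_measure}
Let $z\in\overline\Sigma$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $0<t\le1$, $x\in\Sigma$ and measurable $G\subset\Sigma$,
\[
\omega(z+t(x-z))\ge t^{n-N}\omega(x),\qquad \m(z+t(G-z))\ge t^n\m(G).
\]
In particular $\m(B_{tr}(z))\ge t^n\m(B_r(z))$.
\item $C^\infty(\R^N)$ is dense in $W^{1,p}(D,\m)$. If $\varphi\ge0$ has bounded support and $\varphi,|\nabla\varphi|\in L^p(\Sigma,\m)$, then
\begin{equation}\label{eq_lap}
\int_\Sigma\big(n\varphi+(x-z)\cdot\nabla\varphi\big)\dm\ge0.
\end{equation}
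Under \eqref{eq_cone} equality holds, for $\varphi$ of any sign.
\item With $B=B_r(z)$, $5B=B_{5r}(z)$ and $C=C(n,p)$,
\[
\Big(\fint_B\Big|f-\fint_Bf\Big|^{p^*}\Big)^{1/p^*}\le Cr\Big(\fint_{5B}|\nabla f|^p\Big)^{1/p}\qquad(f\in W^{1,p}(5B,\m)),
\]
\[
|f(x)-f(y)|\le C\big(r|x-y|\big)^{1/2}\Big(\fint_{5B}|\nabla f|^{2n}\Big)^{1/(2n)}\qquad(f\in C^1(5B),\ x,y\in B).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the concavity and positivity of $\sigma$. For $f\ge0$ it gives
\begin{equation}\label{eq_contract}
\int_Gf(z+t(x-z))\dm(x)\le t^{-n}\int_{z+t(G-z)}f\dm .
\end{equation}
Density follows by contracting towards an interior point of $D$ and mollifying. Differentiating \eqref{eq_contract} at $t=1$, with $G=\Sigma$ and $f=\varphi$ Lipschitz, gives \eqref{eq_lap}, and the general case follows by density. Under \eqref{eq_cone} there is equality in \eqref{eq_contract}.

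For (c), integrate $\nabla f$ along the segment joining two points of the convex set $B$, and apply \eqref{eq_contract} with $t\ge1/2$ to each half. This yields $\fint_B\fint_B|f(x)-f(y)|\le2^{n+1}r\fint_B|\nabla f|$. Together with (a), this Poincar\'e inequality implies both estimates by \cite[Theorem 5.1]{HK}.
\end{proof}

\subsection{Regularity and comparison}

A field $Z\in\partial\Phi(\nabla v)$ satisfies $Z\cdot\nabla v\ge\Lambda^{-p}|\nabla v|^p$ and $|Z|\le\Lambda^p|\nabla v|^{p-1}$. The De Giorgi--Moser theory \cite{Ser,Tru} uses only these two bounds, volume doubling and the Sobolev--Poincar\'e inequality; see \cite{BB,GMP} for its form on metric measure spaces. By Lemma \ref{lem_measure} it applies on $(\overline\Sigma,|\cdot|,\m)$ with uniform constants. We quote it as follows.

\begin{lemma}\label{lem_moser}
Let $x\in\overline\Sigma$ and $v\in W^{1,p}(B_{4r}(x),\m)$. Suppose that $Z\in\partial\Phi(\nabla v)$ and $\int Z\cdot\nabla\varphi\dm=\int f\varphi\dm$ for all smooth $\varphi$ compactly supported in $\{y\in\R^N:|y-x|<4r\}$.
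\begin{enumerate}[label=\textup{(\roman*)}]
\item If $|f|\le C_1(1+|v|^{p-1})$, then $v$ is H\"older continuous on $B_r(x)$. The exponent and the H\"older norm are controlled by $n,p,\Lambda,r,C_1$ and $\fint_{B_{4r}(x)}|v|^p$.
\item If $v\ge0$ and $|f|\le C_1r^{-p}v^{p-1}$, then $\sup_{B_r(x)}v\le C(n,p,\Lambda,C_1)\inf_{B_r(x)}v$.
\end{enumerate}
\end{lemma}

Let $u$ be a weak solution in $\Sigma\cap\Omega$. By Lemma \ref{lem_measure}(c), the potential $u^{p^*-p}$ is locally in $L^{n/p}(\m)$. Testing with $\eta^pu\min\{u,k\}^{p(\beta-1)}$ on small balls and absorbing the potential term shows that $u$ is locally in $L^s(\m)$ for all finite $s$. Moser iteration then gives local boundedness. This is the Brezis--Kato argument, written out in \cite[Lemma 2.4]{Le}; it needs only the two bounds above and the Sobolev inequality. By Lemma \ref{lem_moser}, $u$ is continuous on $\overline\Sigma\cap\Omega$. If $\Omega$ is a ball or $\R^N$, then $u$ is either positive there or identically zero.

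\begin{lemma}\label{lem_growth}
Let $0\in\Sigma$ and let $u$ be a positive weak solution in $B_R$, with $R\ge8\Lambda^2$. Then
\[
u(x)\ge c\,(1+|x|)^{-\alpha}\inf_{B_1}u\qquad\text{in }B_{R/(4\Lambda^2)},
\]
with $c>0$ structural.
\end{lemma}

\begin{proof}
Write $r=\hat H_0(x)$, $T=R/(2\Lambda)$ and $\psi=\Lambda^{-\alpha}(r^{-\alpha}-T^{-\alpha})\inf_{B_1}u$. Then $\psi<u$ where $r=1/\Lambda$ or $r=T$. Let $\varphi=(\psi-u)_+$ on $\{1/\Lambda<r<T\}$ and $\varphi=0$ elsewhere. Since $(\alpha+1)(p-1)=n-1$, a positive multiple $Y$ of $-r^{-n}x$ lies in $\partial\Phi(\nabla\psi)$ a.e. Applying \eqref{eq_lap} to $r^{-n}\varphi$ gives $\int Y\cdot\nabla\varphi\dm\le0$. By monotonicity of $\partial\Phi$,
\[
0\le\int(Y-Z)\cdot\nabla\varphi\dm\le-\int u^{p^*-1}\varphi\dm .
\]
Hence $\varphi=0$. The claim follows because $r\le T/2$ on $B_{R/(4\Lambda^2)}$.
\end{proof}

\subsection{Approximation by smooth problems}

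We call the data $(H,\Sigma,\sigma)$ \emph{smooth} if $H\in C^\infty(\R^N\setminus\{0\})$ satisfies \eqref{H}, $\Sigma$ is a bounded convex domain of class $C^\infty$, and $\sigma\in C^\infty(\overline\Sigma)$ is positive and concave on $\overline\Sigma$.

\begin{lemma}\label{lem_approx}
Let $0\in\Sigma$ and let $u$ be a positive weak solution in $B_{4R}$. There are smooth data $(H_i,D_i,\sigma_i)$ and functions $v_i\in C^1(\overline{D_i})$, $G_i\in C(\overline{D_i})$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H_i/H\to1$ uniformly, and the domains $D_i\Subset B_{3R}$ increase to $B_{3R}$.
\item With $\Phi_i$ and $\Div_i$ defined by these data, $v_i$ solves $-\Div_i\nabla\Phi_i(\nabla v_i)=G_i$ weakly in $D_i$, with zero flux through $\partial D_i$. It is $C^\infty$ near each point of $\overline{D_i}$ where $\nabla v_i\ne0$.
\item On $\overline{D_i}\cap\{|x|\le R\}$ one has $v_i\le u$, and the supremum of $|v_i-u|+|G_i-u^{p^*-1}|$ over this set tends to zero.
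\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a problem with a unique minimizer.} Let $D=B_{3R}$. Take $\chi\in C_c^\infty(\{|x|<3R\})$ with $\chi=1$ on $\{|x|\le2R\}$, and put $Y=(1-\chi)Z$ and $f=\chi u^{p^*-1}-Z\cdot\nabla\chi$. Testing the equation with $\chi v$ gives $\int_DZ\cdot\nabla v\dm=\int_D(Y\cdot\nabla v+fv)\dm$ for all $v\in W^{1,p}(D,\m)$. With $\Gamma(t)=(1+t^2)^{p/2}$, define
\[
\mathcal J(v)=\int_D\big(\Phi(\nabla v)+\Gamma(v-u)-Y\cdot\nabla v-fv\big)\dm .
\]
Since $Z\in\partial\Phi(\nabla u)$, we have $\mathcal J(v)-\mathcal J(u)\ge\int_D(\Gamma(v-u)-1)\dm$. So $u$ is the only minimizer of $\mathcal J$.

\emph{Step 2: the approximations.} Choose smooth $u_i,f_i,Y_i$ on $\R^N$ such that
\begin{itemize}
\item $u_i\to u$ uniformly on $D$, and $f_i\to u^{p^*-1}$ uniformly on $B_{2R}$;
\item $f_i\to f$ and $Y_i\to Y$ in $L^{p'}(D,\m)$, with $Y_i$ compactly supported in $D\cap\{|x|>2R\}$.
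\end{itemize}
Choose $H_i$ and $D_i$ as in (i), with $\operatorname{supp}Y_i\subset D_i$; see \cite[Section 3.4]{Sch}. Let $\sigma_i$ be a mollification of $\sigma$ with $\sup_{D_i}|\sigma_i/\sigma-1|\to0$. Let $\mathcal J_i$ be the functional on $W^{1,p}(D_i)$ built from these objects. It is convex and coercive, and a minimizer $v_i$ solves the zero-flux problem with
\[
G_i=f_i-\Div_iY_i-\Gamma'(v_i-u_i).
\]
Since $\Gamma'(\pm\infty)=\pm\infty$, the maximum principle shows that $v_i$ is bounded. Bounded solutions of such conormal problems belong to $C^{1,\gamma}(\overline{D_i})$ by \cite[Theorem 2]{Lie}. Near a point where $\nabla v_i\ne0$ the problem is uniformly elliptic with smooth data, and Schauder theory gives smoothness up to the boundary.

\emph{Step 3: convergence.} We have $\mathcal J_i(v_i)\le\mathcal J_i(u)\to\mathcal J(u)$. Hence $v_i$ and $\nabla v_i$, extended by zero, are bounded in $L^p(D,\m)$. By lower semicontinuity every weak limit $v$ satisfies $\mathcal J(v)\le\mathcal J(u)$, so $v=u$.

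On $D_i\cap B_{2R}$ we have $|G_i|\le C(1+|v_i|^{p-1})$. By Lemma \ref{lem_measure}(a) and Lemma \ref{lem_moser}(i), applied to the data $(H_i,D_i,\sigma_i)$, the $v_i$ are uniformly H\"older continuous on the convex sets $D_i\cap B_R$. These sets increase to $B_R$, so $\sup_{D_i\cap B_R}|v_i-u|\to0$. As $\Gamma'(0)=0$, also $\sup_{D_i\cap B_R}|G_i-u^{p^*-1}|\to0$. Subtracting from $v_i$ a constant which tends to zero, we obtain $v_i\le u$.
\end{proof}

\section{The transformed equation and an integral Bochner inequality}\label{sec_bochner}

For a positive weak solution $u$, set
\begin{equation}\label{eq_transform}
w=(u/c_0)^{-1/a},\qquad X=-(ac_0)^{1-p}w^bZ,\qquad Q=\frac{1+L(X)}w,\qquad h=\frac{X\cdot\nabla w}w.
\end{equation}
Because $(a+1)(p-1)=b$, we have $X\in\partial\hat\Phi(\nabla w)$. By \eqref{eq_duality},
\[
h=p'\Big(Q-\frac1w\Big)\in[0,p'Q],\qquad |X|^{p'}+|\nabla w|^p\le CwQ .
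\]
Since $a(p^*-1)=b+1$, our choice of $c_0$ turns \eqref{eq_main} into $\Div(w^{-b}X)=nw^{-b-1}$. By the product rule and $bp'=n$, this is equivalent to
\begin{equation}\label{eq_w}
\Div X=nQ,
\end{equation}
again with zero flux through $\partial\Sigma$. The bubble $U_{0,1}$ corresponds to
\[
\bar w=1+L(x),\qquad X=x,\qquad Q=1 .
\]
The problem is invariant under $w\mapsto\lambda^{-1}w(z+\lambda\,\cdot)$, with $\Sigma$ and $\omega$ transformed accordingly.

We now describe the approximate solutions on which the estimates are proved. Fix a structural constant $C_0$, whose value is determined at the end of Section \ref{sec_contact}. A \emph{model of size $R\ge1$} consists of smooth data $(H,\Sigma,\sigma)$ with $0\in\Sigma$ and $(2\Lambda)^{-1}|\xi|\le H(\xi)\le2\Lambda|\xi|$, and of a function $w\in C^1(\overline{B_R})$, subject to the following conditions. We put $X=\nabla\hat\Phi(\nabla w)$ and define $Q$ and $h$ by \eqref{eq_transform}.
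\begin{enumerate}[label=\textup{(M\arabic*)}]
\item $1\le w\le C_0(1+|x|)^{p'}$.
\item $w$ is $C^\infty$ on the \emph{regular set} $\{x\in\overline\Sigma:|x|<R,\ \nabla w(x)\ne0\}$.
\item There is a continuous $g$ with $|g|\le e^{-R}$ such that
\begin{equation}\label{eq_model}
\int\big(X\cdot\nabla\varphi+(nQ+g)\varphi\big)\dm=0
\end{equation}
for all Lipschitz $\varphi$ with compact support in $\overline\Sigma\cap\{|x|<R\}$.
\end{enumerate}
In a model, $L\in C^1(\R^N)$ and $(\nabla L)(X)=\nabla w$. On the regular set define
\[
E=DX-Q\,\mathrm{Id},\qquad J=X\cdot\nabla Q,\qquad V=EX-gX .
\]

\begin{lemma}\label{lem_bochner}
On the regular set of a model,
\begin{equation}\label{eq_algebra}
V\cdot\nabla w=w(J-gh),\qquad V\cdot\nabla Q\ge\frac{J^2}h-gJ .
\end{equation}
If $\Psi\ge0$ is Lipschitz with compact support in the regular set, then
\begin{equation}\label{eq_bochner}
\int w^{1-n}V\cdot\nabla\Psi\dm\le C\int w^{1-n}|g|(Q+1)\Psi\dm,\qquad C=C(n,p).
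\end{equation}
\end{lemma}

\begin{proof}
Write $M=DX=\mathcal AD^2w$, where $\mathcal A=D^2\hat\Phi(\nabla w)$ is symmetric and positive definite and $\mathcal A\nabla w=(p-1)X$. Differentiating $wQ=1+L(X)$ gives $w\nabla Q=E^{\mathsf T}\nabla w$. Hence $EX\cdot\nabla w=wJ$, which is the first claim. Since $\mathcal AE^{\mathsf T}=E\mathcal A$, we also get $(p-1)EX=w\mathcal A\nabla Q$. The Cauchy--Schwarz inequality for $\mathcal A$ gives
\[
(p-1)^2J^2=(\mathcal A\nabla w\cdot\nabla Q)^2\le(\mathcal A\nabla w\cdot\nabla w)(\mathcal A\nabla Q\cdot\nabla Q)=(p-1)^2h\,EX\cdot\nabla Q,
\]
which is the second claim.

Let $P=\Div X=nQ+g$. A direct computation gives
\[
\Div(MX-PX)=\tr(M^2)-D^2\log\omega(X,X)-P^2 .
\]
The matrix $M$ is similar to the symmetric matrix $\mathcal A^{1/2}D^2w\mathcal A^{1/2}$, so $\tr(M^2)\ge(\tr M)^2/N$. By concavity of $\sigma$, $-D^2\log\omega(X,X)\ge(n-N)(X\cdot\nabla\log\sigma)^2$. Since $P=\tr M+(n-N)X\cdot\nabla\log\sigma$, the sum of these two lower bounds is at least $P^2/n$. As $V=MX-PX+(n-1)QX$, we obtain
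\[
\Div V\ge-\frac{n-1}nP^2+(n-1)(J+QP)=(n-1)\Big(J-\frac{gP}n\Big).
\]
With \eqref{eq_algebra} this yields
\[
\Div(w^{1-n}V)\ge(n-1)w^{1-n}g\Big(h-\frac Pn\Big)\ge-Cw^{1-n}|g|(Q+1).
\]
On $\partial\Sigma$ the field $X$ is tangent. Differentiating $X\cdot\nu=0$ along $X$ and using convexity gives $V\cdot\nu=MX\cdot\nu=-X\cdot(D\nu)X\le0$. The divergence theorem now gives \eqref{eq_bochner}.
\end{proof}

\section{The sharp bound for the pressure in the mean}\label{sec_pressure}

\begin{proposition}\label{prop_pressure}
Let $1<\ell\le2$. There is $k_0=k_0(n,p,\ell)$ such that, for every integer $k\ge k_0$ and every model of size $R$,
\[
\fint_{B_s}(Q-\ell)_+^{k+1}\le C\Big(\frac sR\Big)^{n(p'-1)}\qquad(1\le s\le R/2),
\]
where $C=C(n,p,\Lambda,\ell,k)$.
\end{proposition}

\begin{proof}
Let $F=(Q-\ell)_+$. On $\{Q\ge\ell\}$ we have $h\ge p'(1-1/\ell)Q>0$, so this closed set contains no critical point of $w$. For $t\ge1$ put
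\[
\beta(t)=\Big(\frac t{t-1/\ell}\Big)^b,\qquad\vartheta(t)=t^{1-n}\exp\Big(-\int_1^t\beta(s)\frac{ds}s\Big).
\]
Then $1\le\beta\le\beta(1)$ and $\beta(t)-1\le C/t$, so $ct^{-n}\le\vartheta(t)\le t^{-n}$. Below, $\beta$ and $\vartheta$ are evaluated at $w$. We take
\[
k\ge k_0:=\max\{2,\ 1+4\beta(1)/a,\ np'\}.
\]
Let $\eta\in C_c^\infty(\{|x|<R\})$ satisfy $0\le\eta\le1$, $\eta=1$ on $\{|x|\le R/2\}$ and $R|\nabla\eta|+R^2|D^2\eta|\le C$. Set $\zeta=\eta^{p(k+2)}$. On $\{F>0,\ \eta>0\}$, over which all integrals below are taken, define
\[
d\mathfrak n=\vartheta\zeta\dm,\qquad\tau=\frac{|X|}{R\eta}+|g|,\qquad\mathcal E=\int Q\big(\tau F^k+\tau^2F^{k-1}\big)\dn .
\]
Note that $|X\cdot\nabla\zeta|\le C\tau\zeta$, $|D^2\zeta(X,X)|\le C\tau^2\zeta$, and $Q\ge\max\{1,F\}$.

\emph{Step 1: the cut-off term.} We have
\[
V\cdot\nabla\zeta=X\cdot\nabla(X\cdot\nabla\zeta)-D^2\zeta(X,X)-(Q+g)X\cdot\nabla\zeta .
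\]
Testing \eqref{eq_model} with $\vartheta F^kX\cdot\nabla\zeta$ gives
\[
\int\vartheta F^kX\cdot\nabla(X\cdot\nabla\zeta)\dm=-\int(X\cdot\nabla\zeta)\Big[k\vartheta F^{k-1}J+\big(w\vartheta'h+(nQ+g)\vartheta\big)F^k\Big]\dm .
\]
Since $|w\vartheta'|\le C\vartheta$, it follows that
\begin{equation}\label{eq_cutoff}
\Big|\int\vartheta F^kV\cdot\nabla\zeta\dm\Big|\le C\int\tau F^{k-1}|J|\dn+C\mathcal E .
\end{equation}

\emph{Step 2: the Bochner inequality.} Take $\Psi=F^kw^{n-1}\vartheta\zeta$ in \eqref{eq_bochner}. By \eqref{eq_algebra} and \eqref{eq_cutoff},
\[
\int\Big(kF^{k-1}\frac{J^2}h-\beta F^kJ\Big)\dn\le C\int\tau F^{k-1}|J|\dn+C\mathcal E .
\]
We use the two elementary inequalities
\[
C\tau|J|\le\frac{J^2}h+C'\tau^2Q,\qquad(k-1)\frac{J^2}h\ge2\beta FJ-\frac{\beta^2hF^2}{k-1}.
\]
They give
\begin{equation}\label{eq_step2}
\int\Big(\beta F^kJ-\frac{\beta^2}{k-1}hF^{k+1}\Big)\dn\le C\mathcal E .
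\end{equation}

\emph{Step 3: the sign of the main term.} Testing \eqref{eq_model} with $\beta\vartheta\zeta F^{k+1}$ gives
\[
(k+1)\int\beta F^kJ\dn\ge\int\beta hF^{k+1}\Big(n-1+\beta-\frac{w\beta'}\beta-\frac{nQ}h\Big)\dn-C\mathcal E .
\]
On $\{Q>\ell\}$,
\[
\frac{nQ}h=\frac{bw}{w-1/Q}\le\frac{bw}{w-1/\ell}=b-\frac{w\beta'}\beta,
\]
so the bracket is at least $a+\beta$. Moreover $a+\beta-\frac{k+1}{k-1}\beta\ge a/2$ by the choice of $k$. Thus \eqref{eq_step2} implies $\int QF^{k+1}\dn\le C\mathcal E$. If $C_1$ is large, the part of $\mathcal E$ over $\{F>C_1\tau\}$ is absorbed by the left-hand side. Therefore
\begin{equation}\label{eq_step3}
\int QF^{k+1}\dn\le C\int_{\{F\le C_1\tau\}}Q\tau^{k+1}\dn .
\end{equation}

\emph{Step 4: conclusion.} Put $y=w^{1/p'}/R$. By (M1) and (M3), $|g|\le y\le C$, and so $\tau\le CyQ^{1/p'}/\eta$. Where $F\le C_1\tau$ we get $Q\le2+CQ^{1/p'}/\eta$, hence $Q\le C\eta^{-p}$ and $\tau\le Cy\eta^{-p}$. On this set
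\[
Q\tau^{k+1}\vartheta\zeta\le Cw^{-n}y^{k+1}=CR^{-np'}y^{k+1-np'}\le CR^{-np'} .
\]
So \eqref{eq_step3} gives $\int_{B_{R/2}}w^{-n}F^{k+1}\dm\le CR^{-np'}\m(B_R)$. It remains to use $w\le Cs^{p'}$ on $B_s$ and $\m(B_R)\le(R/s)^n\m(B_s)$.
\end{proof}

\section{First contact and local rigidity}\label{sec_contact}

In this section we consider a sequence of models of sizes $R_j\to\infty$ with $w_j(0)\to1$. The data may depend on $j$. We drop the index, and all limits are taken as $j\to\infty$. A \emph{scale} is a sequence $s=s_j\ge1$ with $s/R\to0$. If a quantity tends to zero along every scale, then it does so uniformly over the radii between $1$ and any given scale. Recall that $\bar w=1+L(x)$ is comparable to $(1+|x|)^{p'}$.

\begin{proposition}\label{prop_rigid}
For every scale $s$, $\sup_{B_s}|w/\bar w-1|\to0$.
\end{proposition}

We first prove the one-sided estimates.

\begin{lemma}\label{lem_upper}
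Let $s$ be a scale.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\fint_{B_s}(Q-1)_+^k\to0$ for every fixed $k\ge1$.
\item For large $j$, $|w(x)-w(y)|\le Cs^{p'}(|x-y|/s)^{1/2}$ on $B_s$. Consequently, if $(w-\bar w)_+$ or $|w-\bar w|$ has mean $o(s^{p'})$ on $B_s$, then its supremum on $B_s$ is $o(s^{p'})$.
\item $\sup_{B_s}(w-\bar w)_+=o(s^{p'})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Proposition \ref{prop_pressure} and H\"older's inequality, since $\ell>1$ is arbitrary.

On $B_{5s}$ we have $|\nabla w|\le Cs^{p'-1}Q^{1/p}$. So (a) and Lemma \ref{lem_measure}(c) give the H\"older bound in (b), which $\bar w$ also satisfies. The consequence holds because $\m(B_{\epsilon s}(x)\cap B_s)\ge(\epsilon/2)^n\m(B_s)$ for $x\in B_s$ and $0<\epsilon<1$.

For (c), fix $\ell\in(1,2]$ and $\epsilon\in(0,1)$, and put $\phi=(p'(w-1/\ell))^{1/p'}$. By \eqref{eq_duality},
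\[
\hat H(\nabla\phi)^p=\frac{wQ-1}{w-1/\ell}\le\ell+C_\ell(Q-1)_+ .
\]
The right-hand side is at least $1$, so it also bounds $\hat H(\nabla\phi)$. Integrating along rays,
\[
\phi(x)\le\phi(\epsilon x)+\hat H_0(x)\Big(\ell+C_\ell\int_\epsilon^1(Q-1)_+(tx)\,dt\Big).
\]
By \eqref{eq_contract} and (a), the mean of the last integral over $B_s$ tends to zero. By (b) and $w(0)\to1$, we have $\phi(\epsilon x)\le Cs(\ell-1+\epsilon^{1/2}+o(1))^{1/p'}$ on $B_s$. Also $w-\bar w\le Cs^{p'-1}(\phi-\hat H_0)_+$ there. Letting $j\to\infty$, and then $\epsilon\to0$ and $\ell\to1$, we find that $(w-\bar w)_+$ has mean $o(s^{p'})$. Now apply (b).
\end{proof}

The next lemma carries equality from one scale to any fixed multiple of it. It also starts the argument at the unit scale.

\begin{lemma}[Propagation]\label{lem_propagation}
Let $s$ be a scale such that either $s\equiv1$ or $\fint_{B_s}(1-Q)_+\to0$. Then, for every fixed $K\ge1$,
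\[
\sup_{B_{Ks}}|w-\bar w|=o(s^{p'}),\qquad\fint_{B_{Ks}}(1-Q)_+\to0 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a convexity inequality.} Let $\Theta=p'L(x)-w$. Convexity and homogeneity of $L$ give
\[
x\cdot\nabla w=x\cdot(\nabla L)(X)\le L(x)+(p'-1)L(X),\qquad X\cdot\nabla L(x)\le L(X)+(p'-1)L(x).
\]
Since $x\cdot\nabla L(x)=p'L(x)$ and $X\cdot\nabla w=p'L(X)$, we deduce
\begin{equation}\label{eq_convex}
(x-X)\cdot\nabla\Theta\ge(p'-1)\big(L(x)-L(X)\big).
\end{equation}
The difference on the right can be written in two ways:
\[
L(x)-L(X)=\bar w(1-Q)+Q(\bar w-w)=w(1-Q)+(\bar w-w).
\]
Taking the average of the two expressions, we get
\begin{equation}\label{eq_defect}
L(x)-L(X)\ge\tfrac12\mathcal D-e,\qquad\mathcal D:=\bar w(1-Q)_++|\bar w-w|,
\end{equation}
where $e=(w+\bar w)(Q-1)_++(Q+1)(w-\bar w)_+$. By Lemma \ref{lem_upper}, $e$ has mean $o(s^{p'})$ on every fixed multiple of $B_s$.

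\emph{Step 2: the test function.} Choose $T=K_1s^{p'}$, with $K_1\ge2$ fixed, so that $p'L\le T/2$ on $B_{Ks}$. Then fix $K_2>K$ so that $(p'-1)L(x)-1\ge2T$ for $|x|\ge K_2s/2$. By Lemma \ref{lem_upper}(c), for large $j$ we have $\Theta\ge-T$ on $B_{K_2s}$, and $\Theta>T$ on $B_{K_2s}\setminus B_{K_2s/2}$. Put $\gamma=(1-\Theta/T)_+$ on $B_{K_2s}$ and $\gamma=0$ elsewhere. This function is Lipschitz, $0\le\gamma\le2$, and $\gamma\ge1/2$ on $B_{Ks}$.

For a fixed integer $m\ge2$, subtract \eqref{eq_model} from \eqref{eq_lap}, both with $\varphi=\gamma^m$. By \eqref{eq_convex}, \eqref{eq_defect} and doubling,
\begin{equation}\label{eq_prop}
\frac{m(p'-1)}{2T}\int\gamma^{m-1}\mathcal D\dm\le2n\int\gamma^{m-1}(1-Q)_+\dm+o(\m(B_s)).
\end{equation}

\emph{Step 3: absorption.} Outside $B_s$ we have $\bar w\ge cT$, with $c>0$ independent of $j$ and $m$. If $s\equiv1$, this holds on all of $\Sigma$. Choose $m$ with $m(p'-1)c\ge8n$. Then the part of the right-hand side of \eqref{eq_prop} over $\{\bar w\ge cT\}$ is at most half of the left-hand side. The remaining part is $o(\m(B_s))$ by hypothesis. Hence $\fint_{B_{Ks}}\mathcal D=o(s^{p'})$. The first conclusion follows from Lemma \ref{lem_upper}(b). The second follows from the lower bound on $\bar w$ and the hypothesis on $B_s$.
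\end{proof}

The constants in Lemma \ref{lem_propagation} deteriorate as $K$ grows. To reach large scales we use the Bochner inequality once more.

\begin{lemma}[The neck]\label{lem_neck}
Let $\rho\to\infty$ be a scale such that $w\ge\bar w/2$ on $B_\rho$. Then $\fint_{B_{c\rho}}(1-Q)_+\to0$ for a structural $c\in(0,1)$.
\end{lemma}

\begin{proof}
Multiply $\omega$ by a constant so that $\m(B_1)=1$. Then $\m(B_r)\le r^n$ for $r\ge1$. All integrals in this proof are over subsets of $B_\rho$, where $w$ is comparable to $(1+|x|)^{p'}$. For $f\ge0$ put $[f]=\sup_{1\le r\le\rho}\fint_{B_r}f$. A dyadic decomposition gives, for $1\le r\le\rho$,
\begin{equation}\label{eq_dyadic}
\int_{B_r}\frac{f\dm}{(1+|x|)^\gamma}\le Cr^{n-\gamma}[f]\quad(\gamma<n),\qquad\int_{B_\rho\setminus B_r}\frac{f\dm}{(1+|x|)^\gamma}\le Cr^{n-\gamma}[f]\quad(\gamma>n).
\end{equation}
By Lemma \ref{lem_upper}(a), $[Q]\le C$ and $[Q(Q-1)_+]\to0$.

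Let $S=c_1\rho^{p'}$, with $c_1$ so small that $\bar w>4S$ for $|x|\ge\rho/2$. Let $\kappa(t)=(1-t/S)_+$. On $B_\rho$, the functions $\kappa(w)$ and $\kappa(\bar w)$ vanish outside $B_{\rho/2}$. Define three measures on $B_\rho$:
\[
d\pi=n\kappa(w)w^{-b-1}\dm,\qquad d\mu=\frac{w^{1-b}h}S\mathbf 1_{\{w<S\}}\dm,\qquad d\bar\mu=\frac{p'\bar w^{1-b}}S\mathbf 1_{\{\bar w<S\}}\dm .
\]
We write $|\pi|,|\mu|,|\bar\mu|$ for their masses. By \eqref{eq_dyadic} and $bp'=n$, these masses are bounded. For fixed $K\ge1$ and $\epsilon\in(0,1)$ and large $j$,
\begin{equation}\label{eq_tails}
\pi(B_\rho\setminus B_K)\le CK^{-p'},\qquad(\mu+\bar\mu)(B_{\epsilon\rho})\le C\epsilon^{p'},\qquad\int(Q-1)_+\,d(\mu+\bar\mu)\to0 .
\end{equation}
Lemma \ref{lem_propagation} with $s\equiv1$ and the first bound in \eqref{eq_tails} give
\begin{equation}\label{eq_core}
\int(1-Q)_+\,d\pi\to0,\qquad|\pi|=n\int\kappa(\bar w)\bar w^{-b-1}\dm+o(1)\ge c>0 .
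\end{equation}
Finally, testing \eqref{eq_model} with $\kappa(w)w^{-b}\psi$, where $\psi$ is Lipschitz, gives
\begin{equation}\label{eq_flux}
\int\psi\,d\mu=\int\psi\,d\pi+\int\kappa(w)w^{-b}(X\cdot\nabla\psi+g\psi)\dm .
\end{equation}
Here and below, every term containing $g$ is bounded by $e^{-R}$ times a power of $R$, and so is $o(1)$. Taking $\psi=1$ gives $|\mu|=|\pi|+o(1)$.

\emph{Step 1: $\int|1-Q|\,d\mu\to0$.} Let $\theta_\epsilon$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\epsilon]$ and to $1$ on $[2\epsilon,\infty)$, with $\theta_\epsilon'\le2/\epsilon$. We evaluate it at $L(X)$. Let $\chi(t)=\int_t^\infty\kappa(s)s^{n-2-b}\,ds$, and take $\Psi=\chi(w)\theta_\epsilon$ in \eqref{eq_bochner}. Since $\nabla(L(X))=w\nabla Q+Q\nabla w$, \eqref{eq_algebra} gives
\[
V\cdot\nabla(L(X))\ge w\Big(\frac{J^2}h+(Q-g)J-gQh\Big)\ge-Cwh(Q+1)^2 .
\]
As $wh=p'L(X)$, the term containing $\theta_\epsilon'$ is at least $-C_j\,\m(\{\epsilon\le L(X)\le2\epsilon\})$. For fixed $j$, this tends to zero with $\epsilon$. The term containing $\chi'$ equals $-\int\theta_\epsilon\kappa(w)w^{-b}(J-gh)\dm$. Therefore
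\[
\liminf_{\epsilon\to0}\int\theta_\epsilon\kappa(w)w^{-b}J\dm\ge-o(1).
\]
The function $Q_\epsilon=w^{-1}\big(1+\int_0^{L(X)}\theta_\epsilon(s)\,ds\big)$ is of class $C^1$ and tends to $Q$ uniformly. It satisfies $X\cdot\nabla Q_\epsilon=\theta_\epsilon J+(\theta_\epsilon Q-Q_\epsilon)h$, and the last term tends to zero boundedly. Taking $\psi=Q_\epsilon$ in \eqref{eq_flux} and letting $\epsilon\to0$, we get $\int Q\,d\mu\ge\int Q\,d\pi-o(1)$. Hence
\[
\int(1-Q)\,d\mu\le\int(1-Q)\,d\pi+o(1)\le o(1)
\]
by \eqref{eq_core}. The claim follows from \eqref{eq_tails}.

\emph{Step 2: $\int|w-\bar w|\,d\mu=o(S)$.} Put $\phi=(p'w)^{1/p'}$, $t=h/p'=Q-1/w$ and $\psi=\hat H_0-\phi$. Then $X\cdot\nabla\hat H_0\le\hat H_0(X)=\phi\,t^{1/p'}$ and $X\cdot\nabla\phi=\phi\,t$. Also $\int|\psi|\,d\pi\le C$ by \eqref{eq_dyadic}, since $p'>1$. So \eqref{eq_flux} gives
\[
\int\psi\,d\mu\le C+\int\kappa(w)w^{-b}\phi\,\big(t^{1/p'}-t\big)\dm .
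\]
Fix $\epsilon\in(0,1)$. On $\{w<\epsilon S\}$ we use $t^{1/p'}-t\le1$, and this set contributes at most $C\epsilon^{1/p'}\rho$ by \eqref{eq_dyadic}. On $\{\epsilon S\le w<S\}$ we use $t^{1/p'}-t\le\epsilon+C_\epsilon t|1-t|$. This set contributes at most
\[
C\epsilon\rho+C_\epsilon\rho\int\Big(|1-Q|+\frac1{\epsilon S}\Big)d\mu=C\epsilon\rho+o(\rho),
\]
by Step 1. Thus $\int\psi\,d\mu\le o(\rho)$. By Lemma \ref{lem_upper}(c), $\psi\ge-o(\rho)$ uniformly on $B_\rho$. Hence $\int|\psi|\,d\mu=o(\rho)$. The claim follows because $|w-\bar w|\le1+C\rho^{p'-1}|\psi|$.

\emph{Step 3: $|\mu|\le\int Q\,d\bar\mu+o(1)$.} Fix $\epsilon\in(0,1/2)$. On the set
\[
G=\{\epsilon S<\bar w<S,\ |w-\bar w|\le\epsilon^2S\}
\]
we have $d\mu\le(1+C\epsilon)Q\,d\bar\mu$. The rest of $\{w<S\}$ is covered by three sets.
\begin{itemize}
\item The set $\{\bar w\le\epsilon S\}$ has $\mu$-measure at most $C\epsilon$, by \eqref{eq_tails}.
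\item The set $\{|w-\bar w|>\epsilon^2S\}$ has $\mu$-measure $o(1)$, by Step 2.
\item The shell $\{S\le\bar w\le(1+\epsilon)S\}$ has $\m$-measure at most $C\epsilon\rho^n$, by Lemma \ref{lem_measure}(a) applied to the sublevel sets of $L$. On it $d\mu\le C\rho^{-n}Q\dm$, so its $\mu$-measure is at most $C\epsilon+o(1)$.
\end{itemize}
Since $\epsilon$ is arbitrary, the claim follows.

\emph{Step 4: conclusion.} Apply \eqref{eq_lap} to $\kappa(\bar w)\bar w^{-b}$. As $x\cdot\nabla\bar w=p'(\bar w-1)$ and $bp'=n$, we obtain
\[
n\int\kappa(\bar w)\bar w^{-b-1}\dm\ge\frac{p'}S\int_{\{\bar w<S\}}(\bar w-1)\bar w^{-b}\dm=|\bar\mu|-o(1).
\]
Here we used $\int\bar w^{-b}\dm\le C\rho=o(S)$, which follows from \eqref{eq_dyadic} with $\gamma=n-1$. Together with \eqref{eq_core}, Step 3 and \eqref{eq_tails}, this gives
\[
|\bar\mu|-o(1)\le|\pi|\le\int Q\,d\bar\mu+o(1)\le|\bar\mu|+o(1).
\]
Therefore $\int(1-Q)_+\,d\bar\mu\to0$, and $|\bar\mu|\ge c>0$ for large $j$.

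On $\{\bar w<S\}\setminus B_{\epsilon\rho}$ the density of $\bar\mu$ with respect to $\m$ lies between $c_\epsilon\rho^{-n}$ and $C_\epsilon\rho^{-n}$. So $|\bar\mu|\le C\epsilon^{p'}+C_\epsilon\rho^{-n}\m(B_\rho)$, and a small fixed $\epsilon$ shows that $\m(B_\rho)\ge c'\rho^n$. Now choose $c$ so that $B_{c\rho}\subset\{\bar w<S\}$ for large $j$. For every $\epsilon\in(0,1)$,
\[
\int_{B_{c\rho}}(1-Q)_+\dm\le(\epsilon\rho)^n+c_\epsilon^{-1}\rho^n\int(1-Q)_+\,d\bar\mu .
\]
Thus the left-hand side is $o(\rho^n)$, while $\m(B_{c\rho})\ge c^nc'\rho^n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_rigid}]
Suppose that, along a subsequence, $|w/\bar w-1|\ge\delta$ at points $y_j\in B_s$, where $0<\delta\le1/2$. By Lemma \ref{lem_upper}(c) at the scale $1+|y_j|$, we have $w(y_j)\le(1-\delta)\bar w(y_j)$ for large $j$. Let $x_j\in\overline{B_s}$ be a point of least Euclidean norm at which $w\le(1-\delta)\bar w$, and put $\rho=|x_j|$.

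Lemma \ref{lem_propagation} with $s\equiv1$ shows that $\rho\to\infty$. So $\rho$ is a scale, and $w\ge\bar w/2$ on $B_\rho$. By Lemma \ref{lem_neck}, Lemma \ref{lem_propagation} applies at the scale $c\rho$. With $K=2/c$ it gives $\sup_{B_{2\rho}}|w-\bar w|=o(\rho^{p'})$. This contradicts $(\bar w-w)(x_j)\ge\delta\bar w(x_j)\ge c''\rho^{p'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
By translation and scaling we may take $z=0$ and $\lambda=1$. If the theorem fails for some $\delta$, there are $\varepsilon_j\to0$, radii $\tilde R_j\ge1/\varepsilon_j$, data $(H_j,\Sigma_j,\sigma_j)$ and solutions $u_j$ in $B_{\tilde R_j}$ whose transforms satisfy
\[
w_j\ge1,\qquad w_j(0)\to1,\qquad|w_j(y_j)/\bar w_j(y_j)-1|\ge\delta'>0
\]
at some points $y_j\in B_{\varepsilon_j\tilde R_j}$. Since $u_j\le c_0$, Lemma \ref{lem_moser}(ii) gives $\inf_{B_1}u_j\ge c$. Put $R_j=\tilde R_j/(4\Lambda^2)$. By Lemma \ref{lem_growth}, $w_j\le\frac12C_0(1+|x|)^{p'}$ on $B_{R_j}$ with a structural $C_0$. This is the constant that we use in (M1).

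For each $j$, apply Lemma \ref{lem_approx} to $u_j$ with $R=R_j$, and let $w_{j,i}=(v_i/c_0)^{-1/a}$. For large $i$ this function is well defined on $\overline{D_i}\cap\{|x|\le R_j\}$, and $w_{j,i}\ge w_j\ge1$. The computation leading to \eqref{eq_w} shows that it satisfies \eqref{eq_model} with
\[
g=(ac_0)^{1-p}\,w_{j,i}^b\,\big(G_i-v_i^{p^*-1}\big),
\]
which tends to zero uniformly as $i\to\infty$. Hence we can choose $i=i(j)$ so large that $D_i$ contains $0$ and $y_j$, that $w_{j,i}$ is a model of size $R_j$, and that $|w_{j,i}/w_j-1|\le1/j$ and $|H_{j,i}/H_j-1|\le1/j$. Since $|y_j|=o(R_j)$, these models contradict Proposition \ref{prop_rigid}.
\end{proof}

\section{The Schoen-type estimate and the proof of Theorem \ref{thm_main}}\label{sec_global}

\begin{proof}[Proof of Theorem \ref{thm_schoen}]
We may assume that $u>0$. Let $\varepsilon$ be given by Theorem \ref{thm_local} with $\delta=1/2$, and fix $\theta\in(0,1)$ with $(1-\theta)^{(p+1)a}\ge1-\varepsilon$. Put $d(x)=2R-|x-x_0|$. The function $w/d^p$ has a positive infimum on $B_{2R}(x_0)$. Choose $z\in B_{2R}(x_0)$ with
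\[
(1-\theta)\frac{w(z)}{d(z)^p}\le\inf_{B_{2R}(x_0)}\frac w{d^p},
\]
and set $\lambda=(1-\theta)^{p+1}w(z)$ and $r=\theta d(z)$. On $B_r(z)$ we have $d\ge(1-\theta)d(z)$, and hence $w\ge\lambda$. Moreover
\begin{equation}\label{eq_select}
\frac{r^p}\lambda\ge c\,\frac{R^p}{w(x)}\qquad\text{for all }x\in B_R(x_0).
\end{equation}

Let $M=\sup_{B_{2R}(x_0)}w$. We claim that $M\ge c\,r^{p'}\lambda^{1-p'}$. If $r<\lambda/\varepsilon$, this follows from $M\ge\lambda$. If $r\ge\lambda/\varepsilon$, Theorem \ref{thm_local} gives $u\le\frac32U_{z,\lambda}$ in $B_{\varepsilon r}(z)$. The set $\Sigma$ is not contained in $\{|x-z|\le\varepsilon r/2\}$, for otherwise a test function equal to $1$ on $\Sigma$ would give $\int u^{p^*-1}\dm=0$. By convexity there is $y\in\Sigma$ with $|y-z|=\varepsilon r/2$. Then $M\ge w(y)\ge c\lambda L((y-z)/\lambda)$, which proves the claim.

The claim reads $M^{p-1}\ge c\,r^p/\lambda$. By \eqref{eq_select}, $w(x)M^{p-1}\ge cR^p$ for all $x\in B_R(x_0)$. Raising this to the power $-a$ proves the theorem.
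\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
\emph{Step 1: $u$ is a bubble.} The solution is positive, and we may assume that $0\in\Sigma$. Lemma \ref{lem_growth} with $R\to\infty$ gives $u\ge c_u(1+|x|)^{-\alpha}$ on $\Sigma$. Since $\alpha(p-1)=n-p$, Theorem \ref{thm_schoen} bounds $\sup_{B_R}u$ independently of $R\ge1$. Write $\sup_\Sigma u=c_0\lambda^{-a}$, and choose $z_j\in\Sigma$ with $u(z_j)\to\sup_\Sigma u$. Theorem \ref{thm_local} applies at $z_j$ with arbitrarily large $R$, so $u/U_{z_j,\lambda}\to1$ uniformly on $\Sigma$. Evaluating at $0$ shows that $z_j$ is bounded. A subsequence converges to some $z\in\overline\Sigma$, and $u=U_{z,\lambda}$.

\emph{Step 2: the domain and the weight.} Translate and rescale so that $z=0$ and $\lambda=1$. Then $w=\bar w$. Whatever the selection $X$, \eqref{eq_duality} gives $Q=1$ and $X\cdot\nabla\hat H_0=\hat H_0$ a.e. Testing \eqref{eq_w} with $\psi(\hat H_0)$, where $\psi\in C_c^\infty(\R)$, we get
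\[
\int\big(n\psi(\hat H_0)+\hat H_0\psi'(\hat H_0)\big)\dm=0 .
\]
Extend $\omega$ by zero outside $\Sigma$. Applying this identity to the functions $\psi(t\,\cdot)$ shows that
\[
t^n\int\psi(t\hat H_0)\dm=\int_{\R^N}\psi(\hat H_0(x))\,t^{n-N}\omega(x/t)\,dx
\]
does not depend on $t>0$. For $t\le1$, Lemma \ref{lem_measure}(a) gives $t^{n-N}\omega(x/t)\le\omega(x)$, so equality holds a.e. The open convex sets $t\Sigma$ and $\Sigma$ then agree up to a null set, and hence coincide. By continuity of $\omega$ on $\Sigma$, \eqref{eq_cone} follows.

\emph{Step 3: the converse.} Assume \eqref{eq_cone} with $z=0$. The field $X=x$ lies in $\partial\hat\Phi(\nabla\bar w)$ a.e., and the corresponding pressure is $Q=1$. By the equality case of Lemma \ref{lem_measure}(b), it satisfies \eqref{eq_w} weakly. Undoing \eqref{eq_transform} shows that $U_{0,1}$ is a solution, and scaling gives the other values of $\lambda$.
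\end{proof}

\end{document}
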